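\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Move}{\mathsf{Move}}
\newcommand{\Clear}{\mathsf{Clear}}
\newcommand{\Update}{\mathsf{Update}}

\title{Maximal Independent Set in $O(\log n)$ Space\\
with Read-Only Randomness or Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

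\begin{document}
\maketitle

\begin{abstract}
A maximal independent set (MIS) of an $n$-vertex graph can be found
greedily with about $n$ bits of memory. The parallel algorithm of Luby
[SIAM J. Comput.'86] reduces this to $O(\log^2 n)$ bits. Whether
logarithmic space suffices has remained open, even for algorithms that
may consult a read-only random string or an advice string.

We answer the question positively in both of these models. We give a
zero-error algorithm that finds an MIS of any graph in $O(\log n)$
space and polynomial time, given a random string that it may reread.
Consequently, MIS has polynomial-size branching programs, and it has a
deterministic logspace algorithm under a standard circuit lower-bound
hypothesis. The same holds for maximal matching and
$(\Delta+1)$-coloring. An unconditional uniform deterministic algorithm
remains open.

We build on the recursive sampling idea of Cohen and Roghani
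[arXiv'26]: when each round of an iteration changes weights by bounded
factors, its samples can be obtained by rejection from constantly many
samples of the preceding round. We make such a recursion reversible, so
that the stack holds no vertex names, and prove that the remaining
information amounts to $O(1)$ bits per round on average.
\end{abstract}

\section{Introduction}

An \emph{independent set} in a graph $G=(V,E)$ is a set of pairwise
nonadjacent vertices. It is \emph{maximal} if every other vertex has a
neighbor in it. Finding an MIS is the basic symmetry-breaking problem,
and maximal matching and $(\Delta+1)$-coloring both reduce to it. Since
the work of Karp and Wigderson~\cite{KW85}, Luby~\cite{Lub86}, and Alon,
Babai, and Itai~\cite{ABI86}, it has been a standard test of whether a
greedy procedure can be carried out with limited resources.

The resource considered here is memory. The greedy algorithm records
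every vertex that it selects. A logspace algorithm can record only a
constant number of vertices, and must recompute all other decisions
whenever it needs them.

\paragraph{The space-bounded models.}
The graph has $n$ vertices and is read-only. The output is write-only,
and \emph{space} is the number of read--write bits. A \emph{uniform
deterministic} algorithm receives nothing else. An algorithm with
\emph{read-only randomness} also receives polynomially many random bits,
which it may read repeatedly. This is the multiple-access model studied
by Nisan~\cite{Nis93}, and it differs from the read-once access that
defines $\mathsf{BPL}$. An algorithm with \emph{advice} instead receives
a polynomially long string that depends only on $n$. Logarithmic space
with advice is equivalent to polynomial-size branching programs.

\paragraph{Known algorithms.}
Luby's algorithm has $O(\log n)$ rounds, each computable in logarithmic
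space from the preceding one. Composing the rounds gives space
$O(\log^2n)$. This is the bound for general graphs recorded by Biswas,
Raman, and Saurabh~\cite{BRS21}, who also give an
$O(\Delta\log n)$-space algorithm for maximum degree $\Delta$. We know
of no published bound of $o(\log^2 n)$ for general graphs in any of the
three models.

Other resources are better understood. Ghaffari and
Haeupler~\cite{GH21} obtain $O(\log n)$ randomized time on an
exclusive-read exclusive-write PRAM. Ghaffari and Jiang~\cite{GJ26}
obtain deterministic linear work with polylogarithmic depth. Ghaffari
and Uitto~\cite{GU19} use sparsification to simulate about
$\sqrt{\log n}$ rounds at a time. Closest to our work,
Ghaffari~\cite{Gha22} decides whether a vertex belongs to an MIS with
$\operatorname{poly}(\Delta)\log n$ graph queries. These results do not
give logarithmic space. In particular, a recursion of logarithmic depth
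that saves one vertex per call already takes $\Theta(\log^2n)$ bits,
however few calls it makes.

\paragraph{Known lower bounds.}
Computing the lexicographically first MIS is
$\mathsf P$-complete~\cite{Coo85}, so the freedom to choose the output
appears essential. Distributed MIS algorithms need
$\Omega(\sqrt{\log n/\log\log n})$ rounds~\cite{KMW16}. Hence no such
algorithm yields logarithmic space when each round is simulated with
$\Theta(\log n)$ bits.

\subsection{Our results}

We keep the logarithmic number of rounds and reduce the average cost of
a round to a constant number of bits.

\begin{theorem}[MIS with read-only randomness]\label{thm:main}
There is an algorithm that, given a graph on $n\ge2$ vertices and
read-only access to $O(n\log^2n)$ random bits, either outputs an MIS or
reports failure. It uses $O(\log n)$ space and polynomial time on every
execution. For every graph, it reports failure with probability at most
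$1/n$.
\end{theorem}

Failure is detected, so the algorithm can try several strings in turn.
This gives two deterministic consequences.

\begin{theorem}[Deterministic consequences]\label{thm:det}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item A deterministic $O(\log n)$-space algorithm with polynomial advice
finds an MIS of every graph. Thus, for each $n$, there are $n$
polynomial-size branching programs that compute the indicator vector of
an MIS from the adjacency matrix.
\item Suppose that some language decidable in linear space requires
circuits of size $2^{\Omega(\lambda)}$ at every sufficiently large input
length $\lambda$. Then a uniform deterministic $O(\log n)$-space
algorithm finds an MIS of every graph.
\end{enumerate}
\end{theorem}

\begin{corollary}[Other greedy problems]\label{cor:apps}
Each of the following can be computed in logarithmic space with
read-only randomness, with advice, or uniformly and deterministically
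under the hypothesis of Theorem~\ref{thm:det}(b): a maximal matching in
a hypergraph of arbitrary rank, a $2$-approximate vertex cover of a
graph, and a proper $(\Delta+1)$-coloring of a graph.
\end{corollary}

Theorems~\ref{thm:main} and~\ref{thm:det}(a) are unconditional. We do
not know how to remove the hypothesis from Theorem~\ref{thm:det}(b), and
we claim no improvement for read-once randomness.

\subsection{Technical overview and roadmap}

Our starting point is the matching algorithm of Cohen and
Roghani~\cite{CR26}. They design an iteration whose weights change by
bounded factors, and then sample its iterates without evaluating them.
A draw for one round is a draw for the preceding round that passes an
acceptance test, and the test itself uses only earlier samples. Thus
$T$ rounds cost $2^{O(T)}$ expected queries. We use this design
principle to obtain $O(T)$ space.

\subsubsection{A marking process with bounded reweighting}

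In Section~\ref{sec:process}, each vertex is marked with probability
equal to its weight. A vertex is \emph{clear} if it has no marked
neighbor with a smaller label. Clear marked vertices join the
independent set and remove their neighbors. Among the surviving
vertices, the clear ones double their weight and the others halve it.

The \emph{load} of a vertex is the total weight in its closed
neighborhood. A load grows only if much of that weight is clear. But
any clear neighbor removes the vertex if it is marked. The probability
of surviving a round with clear weight above $x$ is therefore at most
$e^{-x}$. This one estimate gives both termination in $T=O(\log n)$
rounds and the space bound.

\subsubsection{Recursive sampling without saving the caller}

Weights at most double in a round. The vertices that can still be
marked in a given future round therefore form a decreasing sequence of
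candidate sets. We divide these sets into \emph{buckets} using random
names. A bucket at level $j$ is obtained by rejecting some members of
constantly many buckets at level $j-1$.

To test a neighbor $u$ of the current vertex $v$, we overwrite $v$ with
$u$. We retain only the position of $v$ among the neighbors of $u$ in
the bucket of $v$. Running the same sampler in the opposite direction
later recovers $v$. Section~\ref{sec:sampler} implements these moves.
The entire recursion shares one vertex register, and a suspended call
holds a constant number of digits and list positions.

\subsubsection{Bounding every stack at once}

Some lists are long, so the positions cannot be bounded individually by
a constant. We must bound their product along every possible stack. The
vertices on a stack are selected by the same coins that drive the
process, and they may recur.

A stack with a large product gives many realizations of a tree with
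$O(T)$ nodes. Section~\ref{sec:trees} shows that such a tree has only
$n2^{O(T)}$ realizations in expectation. If the loads at its highest
level are small, we sum over that level directly. If a load is large,
we move back to the round that caused it. The probability of a cause
$r$ rounds earlier is doubly exponentially small in $r$, which pays for
the weaker constraints at that earlier time. Section~\ref{sec:space}
takes a union bound over the trees.

\subsection{Broader context}

\paragraph{Marking processes and their simulation.}
Doubling and halving marking probabilities in response to neighbors
comes from Scott, Jeavons, and Xu~\cite{SJX13} and
Ghaffari~\cite{Gha16}. Predicting future marks by inflated thresholds is
used in~\cite{GU19,Gha22}, and our process is a variant of theirs.
Kapralov et al.~\cite{KMNT20} recursively sample a peeling process to
estimate matching size in $O(\log^2n)$ space. Cohen and
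Roghani~\cite{CR26} need Bernoulli factories for their acceptance tests.
Our updates are defined directly from samples, so we do not need them.

\paragraph{Reversible moves and witness trees.}
A move that returns the position needed to undo it is a \emph{rotation
map}~\cite{RVW02}. Reingold~\cite{Rei08} evaluates recursively defined
rotation maps with a constant number of bits per level. His graphs have
constant degree by construction, while our degrees are random and are
controlled only in total along a stack. Bounding a random process by
counting trees of causes is familiar from Moser and
Tardos~\cite{MT10}. The reversible implementation of the sampler and the
tree estimate in Lemma~\ref{lem:patterns} are the new steps here.

\section{Preliminaries}

\subsection{Computation model}

The input is a simple graph on $V=[n]$, with $n\ge2$, in any encoding
that permits adjacency tests in $O(\log n)$ space. We write $N(v)$ for
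the set of neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. Fix
\[
\ell=\lceil\log_2n\rceil,\qquad T=60\ell,\qquad m=12,\qquad B=2^{m+1}.
\]
For every $v\in V$ and $0\le t\le3T$, the random string contains
\begin{itemize}
\item a \emph{coin} $\rho_t(v)$, uniform on
$\{i2^{-2T}:1\le i\le2^{2T}\}$;
\item a \emph{name} $h_t(v)$, uniform among the strings of length $t$
over the alphabet $[B]$.
\end{itemize}
All coins and names are independent. They occupy $O(n\log^2n)$ bits.
Let $\cF_s$ be the $\sigma$-field generated by the coins $\rho_t(v)$
with $t<s$.

\subsection{Tools}

The following result is needed only for Theorem~\ref{thm:det}(b).

\begin{theorem}[Klivans and van Melkebeek~\cite{KvM02}]\label{thm:kvm}
Under the hypothesis of Theorem~\ref{thm:det}(b), there are maps
$G_S:\{0,1\}^{O(\log S)}\to\{0,1\}^S$, uniformly computable in space
$O(\log S)$, with the following property for all sufficiently large
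$S$. Every circuit of size at most $S$ that accepts at least half of
$\{0,1\}^S$ accepts some output of $G_S$.
\end{theorem}

\section{The marking process}\label{sec:process}

We first define the independent set, without regard to space. Every
vertex starts with weight $p_0(v)=2^{-\ell}$. In round
$j=0,\ldots,T-1$, a vertex $v$ is \emph{marked} if
$\rho_j(v)\le p_j(v)$, and \emph{clear} if it has no marked neighbor
$u<v$. It \emph{joins} if it is both marked and clear. The next weights
are
\begin{equation}\label{eq:update}
p_{j+1}(v)=
\begin{cases}
0&\text{if some vertex of $N[v]$ joins in round $j$},\\
\min\{1,2p_j(v)\}&\text{otherwise, if $v$ is clear},\\
p_j(v)/2&\text{otherwise}.
\end{cases}
\end{equation}
Call $v$ \emph{alive at level $j$} if $p_j(v)>0$. The vector $p_j$ is
$\cF_j$-measurable. Each positive weight is a power of two in
$[2^{-\ell-j},1]$, so, given $\cF_j$, vertex $v$ is marked with
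probability exactly $p_j(v)$.

Adjacent vertices cannot join in the same round, because the larger one
would not be clear. They cannot join in different rounds, because a
vertex of weight zero is never marked. The vertices that join are
therefore independent. They form an MIS if no vertex is alive at
level $T$.

\subsection{A tail bound for surviving vertices}

Define the \emph{load} and the \emph{clear load} of $v$ by
\[
d_j(v)=\sum_{u\in N[v]}p_j(u),\qquad
Y_j(v)=\sum_{u\in N[v]}p_j(u)\,\one[u\text{ is clear in round }j].
\]
The initialization and~\eqref{eq:update} give
\begin{equation}\label{eq:load}
d_0(v)\le1,\qquad d_{j+1}(v)\le\tfrac12d_j(v)+2Y_j(v).
\end{equation}
Let $S_j(v)$ be the event that no vertex of $N[v]$ joins in round $j$.
The next lemma allows some conditioning on the coins, which we will
need in Section~\ref{sec:trees}.

\begin{lemma}[Survival bound]\label{lem:survive}
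Fix $j<T$, a vertex $v$, and the coins of the rounds before $j$. Suppose
that the coins of round $j$ are independent, and that each is either
uniform or uniform conditioned on being at most a fixed threshold. Then
\[
\E\bigl[e^{Y_j(v)}\one[S_j(v)]\bigr]\le1.
\]
In particular, $\Prob\{S_j(v)\text{ and }Y_j(v)>x\}\le e^{-x}$ for every
$x$.
\end{lemma}
\begin{proof}
Each vertex $u$ is marked independently with probability at least
$p_j(u)$. The random variable in the statement is a product with one
factor for each $u\in N[v]$. This factor is
$e^{p_j(u)}\one[u\text{ is unmarked}]$ if $u$ is clear, and $1$
otherwise. Reveal the marks of all vertices in increasing order of
label. Whether $u$ is clear is known before its own mark is revealed.
Its factor therefore has conditional mean either $1$ or at most
$e^{p_j(u)}(1-p_j(u))\le1$. The last claim is Markov's inequality.
\end{proof}

\begin{lemma}[Cause of a large load]\label{lem:cause}
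If $D\ge2$ and $d_s(v)>D$, then $Y_{s-r}(v)>D(3/2)^r/24$ for some
$1\le r\le s$.
\end{lemma}
\begin{proof}
Otherwise, iterating~\eqref{eq:load} gives
\[
d_s(v)\le1+\sum_{r=1}^s2^{2-r}Y_{s-r}(v)
\le1+\frac D6\sum_{r\ge1}(3/4)^r=1+\frac D2\le D.\qedhere
\]
\end{proof}

\subsection{Termination}

\begin{lemma}[Termination]\label{lem:terminate}
With probability at least $1-1/(2n)$, no vertex is alive at level $T$.
\end{lemma}
\begin{proof}
Fix $v$, and omit it from the notation $Y_j,d_j$. All sums are over
$0\le j<T$. Let $U$ count the rounds in which $v$ is not clear. Given
$\cF_j$, round $j$ is such a round with probability at most $d_j$.
Iterating Lemma~\ref{lem:survive}, and separately the inequality
$1+d_j\le e^{d_j}$, gives
\[
\E\Bigl[\one[p_T(v)>0]\,e^{\sum_jY_j}\Bigr]\le1,\qquad
\E\Bigl[2^Ue^{-\sum_jd_j}\Bigr]\le1.
\]
Thus, outside an event of probability $2e^{-3\ell}\le2n^{-4}$, either
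$p_T(v)=0$ or
\[
\sum_jY_j\le3\ell\qquad\text{and}\qquad U\ln2\le\sum_jd_j+3\ell.
\]

Suppose that these inequalities hold and $p_T(v)>0$.
Summing~\eqref{eq:load} gives $\sum_jd_j\le2+4\sum_jY_j\le14\ell$, and
hence $U\le25\ell$. The weight of $v$ starts at $2^{-\ell}$, halves $U$
times, and never exceeds $1$. It therefore doubles at most $\ell+U$
times. In each remaining round, $v$ is clear and has weight $1$, so
$Y_j\ge1$. There are at most $3\ell$ such rounds. It follows that
$T\le2U+4\ell\le54\ell$, a contradiction. A union bound over $v$ gives
failure probability at most $2n^{-3}\le1/(2n)$.
\end{proof}

\section{Reversible recursive sampling}\label{sec:sampler}

We now evaluate the process at a single vertex. This section is
deterministic: its statements hold for every choice of coins and names.

\subsection{Candidates and buckets}

For $0\le j\le T$ and $j\le t\le3T$, define the \emph{candidates of
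class $t$ at level $j$} by
\[
C_{t,j}=\{u:\rho_t(u)\le2^{t-j}p_j(u)\}.
\]
They are alive at level $j$. Since weights at most double,
\begin{equation}\label{eq:nested}
C_{t,j}\subseteq C_{t,j-1}\qquad(j\ge1).
\end{equation}
For $j<T$, the set $C_{j,j}$ consists of the vertices marked in round
$j$. The set $C_{3T,j}$ consists of all vertices alive at level $j$,
because $2^{3T-j}2^{-\ell-j}\ge1$.

A \emph{bucket} of class $t$ and level $j$ is an address $P=(t,\sigma)$
with $\sigma\in[B]^{t-j}$. We write $u\in P$ if $u\in C_{t,j}$ and
$\sigma$ is a prefix of $h_t(u)$. The bucket $Z_j$ of class $j$ and
level $j$ contains exactly the vertices marked in round $j$. For
$j\ge1$, the \emph{children} of $P$ are the level-$(j-1)$ buckets
$P\alpha=(t,\sigma\alpha)$ with $\alpha\in[B]$. By~\eqref{eq:nested},
every member of $P$ lies in exactly one child, which can be read from
its name.

Let $L(v,P)$ list the neighbors of $v$ in $P$, sorted lexicographically
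by $(h_t(u),u)$, and let $\deg(v,P)$ be its length. The definitions give
the following rejection rule for $j\ge1$:
\begin{equation}\label{eq:filter}
\begin{gathered}
L(v,P)\text{ is the concatenation of }L(v,P1),\ldots,L(v,PB),\\
\text{with the entries outside }C_{t,j}\text{ removed}.
\end{gathered}
\end{equation}

\subsection{The three procedures}

All procedures share one vertex register, called the \emph{cursor}. A
call at level $j<T$ has a level-$j$ \emph{home bucket} $P$, and requires
the cursor to hold a vertex $v\in P$ on entry.
\begin{itemize}
\item $\Move(P,Q,a)$ also takes a level-$j$ bucket $Q$ and an integer
$1\le a\le\deg(v,Q)+1$. If $a>\deg(v,Q)$, it returns $\bot$ and leaves
the cursor at $v$. Otherwise it leaves the cursor at the $a$-th entry
$u$ of $L(v,Q)$. It then returns the position $b$ of $v$ in $L(u,P)$,
together with the bit $\one[u<v]$.
\item $\Clear(P)$ reports whether $v$ is clear in round $j$.
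\item $\Update(P)$ returns $p_{j+1}(v)$ and reports whether $v$ joins in
round $j$.
\end{itemize}
The last two procedures restore the cursor to $v$. A successful move is
undone by $\Move(Q,P,b)$.

To \emph{visit $Q$ from $P$}, call $\Move(P,Q,a)$ for $a=1,2,\ldots$
until it returns $\bot$. After each successful move, perform the stated
action at the new cursor and undo the move. If a visit is stopped early,
it stops after undoing its last move.

\paragraph{Procedure $\Clear(P)$.}
Visit $Z_j$ from $P$. Report that $v$ is clear if none of the outward
moves returns the comparison bit $1$.

\paragraph{Procedure $\Update(P)$.}
\begin{enumerate}
\item Call $\Clear(P)$ and save the answer.
\item Visit $Z_j$ from $P$, calling $\Clear(Z_j)$ at each entry. Save one
bit recording whether any entry is clear, that is, whether a neighbor of
$v$ joins.
\item If $j=0$, set $p_j(v)=2^{-\ell}$. Otherwise obtain $p_j(v)$ from
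$\Update(P\alpha)$, where $P\alpha$ is the child containing $v$.
\item Compare $\rho_j(v)$ with $p_j(v)$ to decide whether $v$ is marked.
Return whether $v$ joins and the value in~\eqref{eq:update}.
\end{enumerate}

\paragraph{Procedure $\Move(P,Q,a)$.}
At level $0$ all weights are known. We compute the answer by direct
comparisons and counting, using $O(\log n)$ scratch space and no calls.

At level $j\ge1$, let $P\alpha$ be the child containing $v$. To
\emph{scan $Q$ from $P\alpha$}, visit $Q1,\ldots,QB$ from $P\alpha$ in
this order. At an entry $u\in Q\beta$, call $\Update(Q\beta)$ to obtain
$p_j(u)$. \emph{Accept} the entry if $\rho_t(u)\le2^{t-j}p_j(u)$, where
$t$ is the class of $Q$. Scanning $P$ from a child of $Q$ is defined
symmetrically.
\begin{enumerate}
\item Scan $Q$ from $P\alpha$ until $a$ entries have been accepted.
Return $\bot$ if the scan ends first. Otherwise let the last accepted
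entry have position $a'$ in $L(v,Q\beta)$.
\item Call $\Move(P\alpha,Q\beta,a')$, and save the returned position
$b'$ and comparison bit. Denote the new cursor by $u$.
\item Scan $P$ from $Q\beta$, up to and including position $b'$ of
$L(u,P\alpha)$. Return the number of entries accepted in this scan and
the saved comparison bit.
\end{enumerate}

\begin{lemma}[Correctness]\label{lem:correct}
Every call that meets its entry requirements terminates and behaves as
specified. A stack of calls contains at most three calls at each level.
\end{lemma}
\begin{proof}
Use induction on the level, and within a level take the procedures in
the order $\Move,\Clear,\Update$. Every call is to an earlier procedure
in this order, which also proves the second claim.

For $\Move$ at level $j\ge1$, rule~\eqref{eq:filter} shows that the
first scan accepts the entries of $L(v,Q)$ in order. Step~2 therefore
reaches the required vertex $u\in Q\beta$, and $v$ is entry $b'$ of
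$L(u,P\alpha)$. The second scan accepts the entries of $L(u,P)$ in order
and stops at $v$. This last entry is accepted because $v\in P$. The
count is thus the position of $v$ in $L(u,P)$.

The other procedures follow the definition of a round, since $L(v,Z_j)$
lists the marked neighbors of $v$. In all three procedures, the home
bucket of a recursive call is a bucket in which the cursor is already
known to lie, or the child of such a bucket that contains it. Visits end
at the first $\bot$, so the entry requirements always hold.
\end{proof}

\subsection{What a suspended call stores}\label{sec:frames}

A call is \emph{suspended} while it waits for a recursive call, its
\emph{callee}. Its stack frame has two parts.

The \emph{control part} holds the procedure name, the current
instruction, constantly many bits, and constantly many digits in $[B]$.
It has constant size. The buckets of the callee are determined by this
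part and the buckets of the caller: each is a bucket of the caller, a
specified child of one, or $Z_j$. We therefore store only the home
bucket of the outermost call. Any other address is recomputed by reading
the stack from the bottom, in $O(T)$ scratch space.

The \emph{counter part} holds constantly many list positions and counts,
in binary without padding. A counter is erased when it is no longer
needed. No frame holds a vertex. No frame holds a weight either, since
each returned weight is used before the next call.

To bound the counters, define the \emph{trail} of a suspended call. It
consists of its entry vertex and the vertices reached by those of its
completed moves that have not been undone, each with the bucket in which
it was found. If the callee is one level lower, we place the entry
vertex in the appropriate child of its home bucket. Explicitly, the
trail is a nonempty prefix of
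\[
\begin{array}{ll}
(v,P),\ (u,Z_j)&\text{in $\Clear$, and in steps 1--2 of $\Update$},\\
(v,P\alpha)&\text{in step 3 of $\Update$},\\
(v,P\alpha),\ (u,Q\beta),\ (w,P\gamma)&\text{in $\Move$}.
\end{array}
\]
Consecutive trail vertices are adjacent, and all trail buckets have the
level of the callee. The last pair consists of the callee's entry vertex
and home bucket.

In the first case, call $P$ and $Z_j$ the \emph{relevant} buckets. In
the second case no bucket is relevant. In the third, the children of $P$
and $Q$ are relevant. The \emph{width} $c$ of the frame is the largest
value of $\deg(x,R)$ over trail vertices $x$ and relevant buckets $R$,
or zero if there is no relevant bucket.

\begin{lemma}[Frame size]\label{lem:frame}
A suspended frame of width $c$ occupies $O(1+\log(1+c))$ bits.
\end{lemma}
\begin{proof}
The current position in a visit is at most $c+1$. A saved return
position is at most $c$, because it indexes a list at a vertex that is
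still on the trail. This includes $b'$ in step~3 of $\Move$. The number
of entries accepted in a scan is at most $Bc$. Finally,
by~\eqref{eq:filter}, the argument of a suspended $\Move$ satisfies
$a\le1+\sum_\beta\deg(v,Q\beta)\le1+Bc$.
\end{proof}

\section{Counting trees of candidates}\label{sec:trees}

It remains to bound the product of the widths on a stack. We first count
trees whose nodes use distinct coins, and then allow repetitions.

\subsection{Trees with distinct coins}

\begin{definition}[Patterns and embeddings]\label{def:pattern}
A \emph{pattern} $\tau$ is a rooted tree in which each node $i$ has a
level $j_i\in\{0,\ldots,T\}$ and a class $t_i\in\{j_i,\ldots,3T\}$. The
parent $\pi(i)$ of a nonroot node must satisfy $j_{\pi(i)}\le j_i$. An
\emph{embedding} assigns a vertex $u_i$ to every node so that
\begin{enumerate}[label=(\roman*)]
\item $u_i\in C_{t_i,j_i}$ for every $i$;
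\item for every nonroot $i$, we have $u_i\in N[u_{\pi(i)}]$, and
$u_{\pi(i)}$ is alive at level $j_i$;
\item the pairs $(u_i,t_i)$ are distinct.
\end{enumerate}
Let $X(\tau)$ be the number of embeddings, and put
\[
g(\tau)=\sum_i(t_i-j_i),\qquad \Psi(\tau)=2^{-g(\tau)}\,\E X(\tau).
\]
\end{definition}

A pattern has \emph{type $(s,k)$} if all its levels are at most $s$, it
has at most $k$ nodes at level $s$, and it has at most $m$ nodes at each
lower level. We only need $k=m$ later, but the induction uses larger
values. Set
\[
D_k=2^{12}k^2,\qquad \Gamma_k=2D_k^{\,k}.
\]

\begin{lemma}[Pattern count]\label{lem:patterns}
If $\tau$ has type $(s,k)$, with $0\le s\le T$ and $k\ge m$, then
$\Psi(\tau)\le n\,\Gamma_m^{\,s}\,\Gamma_k$.
\end{lemma}
\begin{proof}
We use one observation twice. Suppose that a pattern has all its levels
at most $q$, and fix an assignment satisfying~(iii). Given $\cF_q$,
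condition~(ii) is determined, as is condition~(i) for nodes of class
less than $q$. If these conditions hold, the assignment is an embedding
exactly when
\begin{equation}\label{eq:product}
\rho_{t_i}(u_i)\le2^{t_i-j_i}p_{j_i}(u_i)
\qquad\text{for all $i$ with }t_i\ge q.
\end{equation}
The right-hand sides are now fixed, and the left-hand sides are distinct
independent coins.

We induct on $s$, for all $k\ge m$ simultaneously. Call an embedding
\emph{light} if $d_s(u_{\pi(i)})\le D_k$ for every nonroot node $i$ at
level $s$. Call it \emph{heavy} otherwise.

\emph{Light embeddings.}
Let $\tau^-$ consist of the nodes below level $s$. If it is nonempty, it
contains the root and has type $(s-1,m)$, so
$\Psi(\tau^-)\le n\Gamma_m^{\,s}$. Condition on $\cF_s$, which determines
the loads $d_s$. By~\eqref{eq:product} with $q=s$, the probability that a
fixed assignment embeds $\tau$ is at most the probability that its
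restriction embeds $\tau^-$, multiplied by
\[
\prod_{i:\,j_i=s}2^{t_i-s}p_s(u_i).
\]
The powers of two cancel against the normalization in $\Psi$.

Sum over the vertices assigned to the level-$s$ nodes, taking children
before parents and retaining only the adjacency and lightness
conditions. A nonroot node contributes at most
\[
\sum_{u\in N[u_{\pi(i)}]}p_s(u)=d_s(u_{\pi(i)})\le D_k.
\]
If $\tau^-$ is empty, the root contributes $\sum_up_s(u)\le n$. In either
case, the contribution of light embeddings to $\Psi(\tau)$ is at most
\begin{equation}\label{eq:light}
n\,\Gamma_m^{\,s}D_k^{\,k}.
\end{equation}
When $s=0$, every embedding is light by~\eqref{eq:load}. This proves the
base case.

\emph{Heavy embeddings.}
By Lemma~\ref{lem:cause}, a heavy embedding has a nonroot node $i$ at
level $s$ and an integer $1\le r\le s$ such that $w=u_{\pi(i)}$
satisfies
\begin{equation}\label{eq:bad}
Y_{s-r}(w)>x_r:=D_k(3/2)^r/24
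\qquad\text{and}\qquad S_{s-r}(w).
\end{equation}
The second condition holds because $w$ is alive at level $s$.

Obtain $\tau_r$ from $\tau$ by replacing every level $j$ with
$\min\{j,s-r\}$, leaving the classes unchanged. This pattern has type
$(s-r,K_r)$, where $K_r=k+mr$, and
\[
g(\tau_r)\le g(\tau)+rK_r.
\]
Both the candidate sets and the sets of alive vertices decrease with
the level. Hence every embedding of $\tau$ is an embedding of $\tau_r$.

Fix $i$, $r$, and an assignment. Condition on $\cF_{s-r}$ and on the
event that this assignment embeds $\tau_r$. By~\eqref{eq:product} with
$q=s-r$, the coins of round $s-r$ remain independent, and each is either
uniform or conditioned to be at most a fixed threshold.
Lemma~\ref{lem:survive} therefore bounds the conditional probability
of~\eqref{eq:bad} by $e^{-x_r}$. Summing over assignments, over $r$, and
over the at most $k$ choices of $i$, we find that heavy embeddings
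contribute at most
\begin{equation}\label{eq:heavy}
\sum_{r=1}^s k\,e^{-x_r}2^{rK_r}\Psi(\tau_r)
\le n\,\Gamma_m^{\,s}\sum_{r\ge1}k\,2^{rK_r}\Gamma_{K_r}e^{-x_r}.
\end{equation}
Here we used the induction hypothesis for $\tau_r$.

Since $m\le k$, we have $K_r\le2kr$. Consequently,
\begin{align*}
\ln\bigl(k\,2^{rK_r}\Gamma_{K_r}\bigr)
&=\ln(2k)+rK_r\ln2+12K_r\ln2+2K_r\ln K_r\\
&\le(2+2+17+8)k^2r^2=29k^2r^2.
\end{align*}
On the other hand, $(3/2)^r\ge r^2/4$ for every integer $r\ge1$, so
$x_r\ge42k^2r^2$. The last sum in~\eqref{eq:heavy} is thus at most
$\sum_{r\ge1}e^{-13r^2}<1$. Adding~\eqref{eq:light}
and~\eqref{eq:heavy} gives
$\Psi(\tau)\le n\Gamma_m^{\,s}(D_k^{\,k}+1)\le n\Gamma_m^{\,s}\Gamma_k$.
\end{proof}

\subsection{Trees with repeated vertices}

A repeated pair $(u,t)$ supplies no new coin. We pay for repetitions
with the random names: a bucket splits $B$ ways at each level, although
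weights grow by a factor of at most two.

A \emph{bucket tree} is a pattern with at most $m$ nodes per level in
which each node $i$ also carries a bucket $P_i$ of class $t_i$ and level
$j_i$. A \emph{realization} is an assignment with $u_i\in P_i$ for all
$i$ that satisfies condition~(ii) of Definition~\ref{def:pattern}.
Distinctness is not required.

\begin{lemma}[Bucket-tree count]\label{lem:buckets}
Every fixed bucket tree has at most $n2^{O(T)}$ realizations in
expectation. The implied constant is absolute.
\end{lemma}
\begin{proof}
The tree has $M\le m(T+1)$ nodes. Order them by nondecreasing level,
with parents before children. For a realization, let $f(i)$ be the first
node that has the same pair $(u_i,t_i)$ as $i$, and let
$F=\{i:f(i)=i\}$. Put $g_F=\sum_{i\in F}(t_i-j_i)$.

Fix a possible map $f$. Define a pattern $\tau_f$ on $F$ by making
$f(\pi(i))$ the parent of each nonroot node $i\in F$. This parent
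precedes $i$, so $\tau_f$ is a pattern of type $(T,m)$. A realization
with map $f$ is determined by its restriction to $F$, and this
restriction is an embedding of $\tau_f$.

The pairs in an embedding are distinct, so their names are independent
of one another and of the coins. The names have the prefixes required by
their buckets with probability $B^{-g_F}$. By Lemma~\ref{lem:patterns}
and $B=2^{m+1}$, the expected number of realizations with map $f$ is at
most
\begin{equation}\label{eq:fixedf}
B^{-g_F}2^{g_F}\Psi(\tau_f)\le2^{-mg_F}\,n\,\Gamma_m^{\,T+1}.
\end{equation}

Next fix $F$ and count the possible maps. Let $o_j$ be the number of
nodes $i'\in F$ with $j_{i'}\le j\le t_{i'}$. A node at level $j$ has at
most $o_j$ possible images, because its image has the same class and no
larger level. Also $\sum_jo_j\le g_F+M$. The number of maps is therefore
at most
\[
\prod_{j=0}^T(1+o_j)^m\le2^{m\sum_jo_j}\le2^{m(g_F+M)}.
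\]
Multiplying by~\eqref{eq:fixedf} and summing over the at most $2^M$ sets
$F$ gives $2^{(m+1)M}n\Gamma_m^{\,T+1}=n2^{O(T)}$.
\end{proof}

\section{From tree counts to logarithmic space}\label{sec:space}

\subsection{The stack bound}

For a vertex $v$ alive at level $j<T$, the \emph{query} $(v,j)$ sets the
cursor to $v$ and calls $\Update(P)$. Here $P$ is the bucket of class
$3T$ and level $j$ that contains $v$. Its address is read from
$h_{3T}(v)$.

\begin{proposition}[Space of a query]\label{prop:space}
There is an absolute constant $K$ such that, with probability at least
$1-1/(2n)$, all queries use at most $K\log_2n$ bits of space.
\end{proposition}
\begin{proof}
Consider the stack at any moment of any query. By
Lemma~\ref{lem:correct}, it has $q\le3T$ suspended frames. Let their
widths be $c_1,\ldots,c_q$. We construct a bucket tree with at least
$\prod_i\max\{1,c_i\}$ realizations.

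\emph{The tree of a stack.}
Start a path with a node for the entry vertex and home bucket of the
outermost call. Append the trails of the suspended frames, from the
outermost to the innermost. When a callee has the same level as its
caller, identify the first pair of that trail with the current end of
the path, which is the same pair. Root the path at its last node. Levels
are then nondecreasing away from the root.

For every frame with $c_i>0$, choose a trail vertex $x$ and a relevant
bucket $R$ with $\deg(x,R)=c_i$. Attach a leaf carrying $R$ to the node
for $x$ in that trail. Each suspended frame has added at most four
nodes, all at the level of its callee. Charge these nodes to the callee,
and charge the initial node to the outermost call. There are at most
three calls per level, so each level has at most $12=m$ nodes.
Forgetting the vertices leaves a bucket tree.

\emph{Its realizations.}
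Assign to the path nodes the vertices from which they came. Consecutive
path nodes at the same level hold adjacent vertices, both alive at that
level. Consecutive path nodes at different levels hold the same vertex,
which is alive at the higher level. Condition~(ii) therefore holds along
the path. The leaf of frame $i$ can be assigned any of the $c_i$ entries
of $L(x,R)$, regardless of the choices at other leaves. This gives at
least $\prod_i\max\{1,c_i\}$ realizations.

\emph{The union bound.}
The bucket tree is determined by the outermost home bucket, the control
parts of the frames, and, for each leaf, a position in a trail and a
choice among at most $2B$ relevant buckets. This description has $O(T)$
bits and contains no vertices or counters. All trees that can arise thus
belong to a fixed family of $2^{O(T)}$ bucket trees.

By Lemma~\ref{lem:buckets}, the expected total number of realizations in
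this family is $n2^{O(T)}$. By Markov's inequality, with probability at
least $1-1/(2n)$ the total is at most $2n^22^{O(T)}=n^{O(1)}$. On this
event, every stack satisfies
\[
\sum_{i=1}^q\log\max\{1,c_i\}=O(\log n).
\]
Lemma~\ref{lem:frame} now bounds the suspended frames by $O(\log n)$
bits in total. The one active frame has constantly many counters, each
at most $n+1$. That frame, the cursor, the outermost address, and the
shared scratch space take another $O(\log n)$ bits.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Make two passes over the vertices. In the first pass, for each $v$, run
the queries $(v,0),(v,1),\ldots$ until one returns weight zero. Report
failure if $p_T(v)>0$ for some $v$, or if a query attempts to exceed the
space bound in Proposition~\ref{prop:space}. Otherwise repeat the queries
in a second pass and output the vertices that join.

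By Lemma~\ref{lem:correct}, any output is the independent set of
Section~\ref{sec:process}. The first pass has verified that no vertex is
alive at level $T$, so this set is maximal. Lemma~\ref{lem:terminate}
and Proposition~\ref{prop:space} bound the failure probability by $1/n$.
For every fixed random string, the machine halts and has polynomially
many configurations. Its running time is therefore polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
(a) Draw $n^2$ independent random strings. A fixed graph causes failure
on all of them with probability at most $2^{-n^2}$. There are
$2^{\binom n2}$ graphs on $[n]$, so some list of $n^2$ strings contains a
successful string for every graph. Use this list as advice, and run the
algorithm with the first string on which the first pass succeeds. The
configuration graph of the resulting machine, with the advice fixed,
gives a branching program for each output bit.

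(b) For a fixed graph, a circuit of size $S=n^{O(1)}$ decides whether a
string is successful, ignoring any unused input bits. It accepts at
least half of all strings. Enumerate the seeds of the generator in
Theorem~\ref{thm:kvm} until its output is successful. Store only the
seed, and recompute each generated bit when it is read. This takes
$O(\log n)$ additional space. The finitely many remaining values of $n$
are handled directly.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
We use the standard reductions; see~\cite{Lub86}. A maximal matching is
an MIS of the graph whose vertices are the input edges, adjacent when
they intersect. In a graph, the endpoints of a maximal matching form a
$2$-approximate vertex cover.

For coloring, take the graph on $V\times[\Delta+1]$ that joins $(v,c)$
to $(v,c')$ for $c'\ne c$, and to $(u,c)$ for $u\in N(v)$. An MIS assigns
at most one color to each vertex, and different colors to adjacent
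vertices. The neighbors of a vertex use at most $\Delta$ colors, so
maximality forces every vertex to be colored. Both auxiliary graphs have
polynomial size and logspace adjacency tests.
\end{proof}

\begin{remark}[Size of the constants]
The constant $K$, and with it the exponent of the running time, is very
large. We chose the parameters to keep the estimates short.
\end{remark}

\section{Conclusion and open questions}

Bounded reweighting lets a sampler for one round be built from
constantly many samplers for the preceding round. For MIS, these
samplers can be made reversible, and their return positions have
logarithmic total length. This gives logarithmic space with read-only
randomness or advice. Two questions remain close to this construction.

\paragraph{Uniform deterministic algorithms.}
Is MIS computable in deterministic logarithmic space unconditionally? It
would suffice to generate, in logarithmic space and with access to the
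graph, polynomially many strings of which one passes the first pass of
our algorithm.

\paragraph{The random greedy MIS.}
Given a uniformly random ordering of the vertices, can the greedy MIS
for that ordering be computed in logarithmic space with high
probability? Our process settles only constantly many steps of
dependence per round. The greedy process can have long chains of
dependence among vertices of nearly equal rank, and our stack bound does
not cover such chains.

\begin{thebibliography}{99}

\bibitem{ABI86}
N.~Alon, L.~Babai, and A.~Itai.
A fast and simple randomized parallel algorithm for the maximal
independent set problem. \emph{J. Algorithms}, 7(4), 1986.

\bibitem{BRS21}
A.~Biswas, V.~Raman, and S.~Saurabh.
Approximation in (poly-) logarithmic space.
\emph{Algorithmica}, 83, 2021. arXiv:2008.04416.

\bibitem{CR26}
E.~Cohen and M.~Roghani.
Optimal LCA and sublinear estimation for bipartite matching in
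$\Delta^{O(1/\varepsilon)}$ queries. arXiv:2611.06024, 2026.

\bibitem{Coo85}
S.~A. Cook.
A taxonomy of problems with fast parallel algorithms.
\emph{Information and Control}, 64, 1985.

\bibitem{Gha16}
M.~Ghaffari.
An improved distributed algorithm for maximal independent set.
In \emph{SODA}, 2016.

\bibitem{Gha22}
M.~Ghaffari.
Local computation of maximal independent set. In \emph{FOCS}, 2022.

\bibitem{GH21}
M.~Ghaffari and B.~Haeupler.
A time-optimal randomized parallel algorithm for MIS.
In \emph{SODA}, 2021.

\bibitem{GJ26}
M.~Ghaffari and C.~Jiang.
True work-efficiency in parallel derandomization.
arXiv:2608.21987, 2026.

\bibitem{GU19}
M.~Ghaffari and J.~Uitto.
Sparsifying distributed algorithms with ramifications in massively
parallel computation and centralized local computation.
In \emph{SODA}, 2019.

\bibitem{KMNT20}
M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard, and J.~Tardos.
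Space efficient approximation to maximum matching size from uniform edge
samples. In \emph{SODA}, 2020. arXiv:1907.05725.

\bibitem{KW85}
R.~M. Karp and A.~Wigderson.
A fast parallel algorithm for the maximal independent set problem.
\emph{J. ACM}, 32(4), 1985.

\bibitem{KvM02}
A.~R. Klivans and D.~van Melkebeek.
Graph nonisomorphism has subexponential size proofs unless the
polynomial-time hierarchy collapses.
\emph{SIAM J. Comput.}, 31(5), 2002.

\bibitem{KMW16}
F.~Kuhn, T.~Moscibroda, and R.~Wattenhofer.
Local computation: Lower and upper bounds. \emph{J. ACM}, 63(2), 2016.

\bibitem{Lub86}
M.~Luby.
A simple parallel algorithm for the maximal independent set problem.
\emph{SIAM J. Comput.}, 15(4), 1986.

\bibitem{MT10}
R.~A. Moser and G.~Tardos.
A constructive proof of the general Lov\'asz local lemma.
\emph{J. ACM}, 57(2), 2010.

\bibitem{Nis93}
N.~Nisan.
On read-once vs.\ multiple access to randomness in logspace.
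\emph{Theoret. Comput. Sci.}, 107(1), 1993.

\bibitem{Rei08}
O.~Reingold.
Undirected connectivity in log-space. \emph{J. ACM}, 55(4), 2008.

\bibitem{RVW02}
O.~Reingold, S.~Vadhan, and A.~Wigderson.
Entropy waves, the zig-zag graph product, and new constant-degree
expanders. \emph{Ann. of Math.}, 155(1), 2002.

\bibitem{SJX13}
A.~Scott, P.~Jeavons, and L.~Xu.
Feedback from nature: An optimal distributed algorithm for maximal
independent set selection. In \emph{PODC}, 2013.

\end{thebibliography}
\end{document}
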